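# The Kadison–Singer problem on ℓ_p

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let 1 < p < ∞. We prove that the index set of any zero-diagonal matrix T can be split into r parts so that each corresponding principal submatrix has ℓ_p operator norm at most C_p r^{-1/2}‖T‖. The order r^{-1/2} is optimal. Consequently, every character of the diagonal algebra has a unique norm-one extension to B(ℓ_p). The main tool is an analogue, outside Hilbert space, of Bownik's discrepancy theorem for positive matrices of small trace and arbitrary rank.

## 1. Introduction

For a real or complex matrix T, let ‖T‖ be its norm as an operator on ℓ_p, and let T_J be its principal submatrix on the index set J. The *paving problem for ℓ_p* asks whether, for each ε > 0, the index set of every zero-diagonal n×n matrix can be split into r(ε,p) parts J with ‖T_J‖ ≤ ε‖T‖. The number of parts must not depend on n. For p = 2 this is Anderson's form [An] of the Kadison–Singer problem.

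### Previous results

- For p = 2, Marcus, Spielman and Srivastava [MSS] proved paving with O(ε^{-4}) parts. Ravichandran and Srivastava [RS] obtained the optimal order O(ε^{-2}). The recent new proofs and extensions [AS, EJ, Ka] also concern the Hilbert space operator norm.
- For p = 1 and p = ∞ the problem reduces to nonnegative matrices, where paving is classical [BHKW, BT2].
- For the remaining p, the strongest results I know are the restriction theorems of Bourgain and Tzafriri [BT1, BT2]. They produce *one* good block of size proportional to n. Removing such blocks successively uses a number of parts of order log n.
- Schechtman [Sc, §1.3] raised the paving question for general matrix norms. He answered it for the Schatten p-norms with p > 2, which are different from the ℓ_p operator norms.

To my knowledge, no paving bound independent of n was known for any p other than 1, 2 and ∞.

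### New results

**Theorem A.** Let 1 < p < ∞. There is a constant C_p such that, for every r ≥ 1 and every zero-diagonal n×n matrix T, there is a partition of {1,…,n} into at most r sets J with
$$\|T_J\|\le C_p\,r^{-1/2}\|T\|.$$
The order r^{-1/2} is optimal for every such p.

The upper bound for p = 2 is due to [RS]. We prove it for all other p.

**Corollary B.** Let 1 < p < ∞. Every character of the diagonal algebra ℓ_∞ ⊂ B(ℓ_p) has exactly one extension to a linear functional of norm one on B(ℓ_p).

By transposition it suffices to prove the upper bound for p > 2. **In the rest of §§1–6 we assume p > 2 and write q = p/(p−1), s = p/2 and s′ = s/(s−1).**

Let S_1,…,S_m : ℝ^n → ℝ^d be linear maps, and let |·| be the Euclidean norm. Put v_i(g) = |S_i g|^q and v(g) = (v_i(g))_i. We say that the family is *bounded by a* if
$$\sum_i v_i(g)\le a^q\|g\|_q^q\qquad\text{for all }g.$$
Define σ(S)² to be the norm of the matrix (|S_i e_j|²)_{j,i} as a map from ℓ_s^m to ℓ_s^n.

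**Theorem C.** For each δ > 0 there is σ_0 = σ_0(p,δ) > 0 with the following property. If (S_i) is bounded by 1 and σ(S) ≤ σ_0, then there are signs x_i = ±1 with
$$\Big|\sum_i x_i|S_ig|^q\Big|\le\delta\|g\|_q^q\qquad\text{for all }g.$$

### Method

At p = q = 2 we would have σ(S)² = max_i tr(S_i^*S_i). Theorem C then becomes the qualitative form of Bownik's theorem [Bo]: positive matrices A_i with ΣA_i ≤ Id and tr A_i ≤ ε admit signs with ‖Σx_iA_i‖ ≤ 4√ε. We follow that paper in allowing arbitrary rank, and our argument resembles it in two ways.

1. **Traces, rather than ranks, control discrepancy.** The quantity σ² is our substitute for the trace. The freedom in the rank is used in §6 to reach the optimal rate.
2. **A two-sided bound comes from the product of two one-sided certificates moved in opposite directions.** In [Bo] this is the product μ[x_1A_1,…,x_mA_m]·μ[−x_1A_1,…,−x_mA_m] of mixed characteristic polynomials. Here it lets us work with one-sided constraints, which is what makes the duality argument of §4 work.

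We do not use the polynomials themselves, which are tied to p = 2. Our certificates are almost translation-invariant probability measures, as in the proof of the Komlós conjecture by Guo, Fang and Lu [GFL] and its simplification by Karingula and Lovett [KL]. Akbas and Sra [AS] used that method for the Hilbert space problem. We construct the measures using q-stable processes, entropy and a martingale estimate.

**Notation.** A *Rademacher vector* is a uniformly random sign vector. H and I denote entropy and mutual information, with natural logarithms. We write Δ(X,u) for the total variation distance between the laws of X and X+u. We use two standard facts.

- If ξ_1,…,ξ_m are independent, then Σ_i I(ξ_i;W) ≤ I(ξ;W).
- Martingale differences satisfy Burkholder's inequality
$$\Big\|\sum_k D_k\Big\|_{L_w}\le C_w\Big(\sum_k\|D_k\|_{L_w}^2\Big)^{1/2},\qquad 2\le w<\infty. \tag{1}$$

## 2. Certificates

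**Lemma 1** ([KL, Lemma 1.4], after [GFL]). Let X be a bounded random vector with values in a closed convex set K ⊂ ℝ^d. Let u_1,…,u_m ∈ ℤ^d satisfy Δ(X,6u_i) ≤ 1/3. Then 𝔼X + Σx_iu_i ∈ K for some signs x_i.

*Proof.* We recall the argument of [KL]. Rounding X down to the grid L^{-1}ℤ^d does not increase Δ(X,6u_i). By letting L → ∞, we may assume that the law P of X has finite support and that K is the convex hull of that support.

Induct on m, for all d at once. The case m = 0 is trivial. Put u = 3u_m and define a law on ℝ^d×{0,1} by
$$P'(y,0)=\tfrac12\max\{P(y+u),P(y-u)\},\qquad P'(y,1)=\tfrac12\min\{P(y+u),P(y-u)\}.$$
Its mean is (𝔼X,β), where β = (1−Δ(X,2u))/2 ≥ 1/3. Sorting a pair of numbers is an ℓ_1-contraction, so the shift distances of P′ along (6u_i,0) are at most 1/3.

By induction there is y_0 = 𝔼X + Σ_{i<m}x_iu_i such that (y_0,β) is an average of points of supp P′. A point labelled 0 is moved into supp P by at least one of ±u. A point labelled 1 is moved there by both. Hence y_0+tu ∈ K for all t in some interval [c−β,c+β] with |c| ≤ 1−β. This interval contains 1/3 or −1/3. ∎

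A *certificate with loss θ* for a property of sign vectors consists of a bounded random vector X, a closed convex set K containing its values, and integer vectors u_i, such that:

- Δ(X,6u_i) ≤ θ for all i;
- every sign vector x with 𝔼X + Σx_iu_i ∈ K has the property.

Concatenating independent certificates adds their losses. So by Lemma 1, **properties whose certificates have total loss at most 1/3 can be satisfied simultaneously.** Replacing each u_i by −u_i gives a certificate for the same property of −x.

**Proposition 2.** For 0 < δ < 1 there is σ_0(p,δ) ∈ (0,1] with the following property. If (S_i) is bounded by a and σ(S) ≤ σ_0 a, then the property
$$\langle x,v(g)\rangle\le\delta a^q\|g\|_q^q\quad\text{for all }g$$
has a certificate with loss δ.

Theorem C follows by taking δ ≤ 1/6 and using two independent copies of this certificate with shifts (u_i,−u_i). This is the counterpart of Bownik's product.

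The proposition extends to complex-linear maps after decreasing σ_0. Indeed, identifying ℂ with ℝ² changes ‖g‖_q and σ(S) by factors of at most 2. We prove the real case in §§3–4.

## 3. Stable vectors

For an integrable random vector F in ℝ^J, put
$$\mathcal R(F)=\sup\ \mathbb E\langle x,F\rangle,$$
where the supremum is over all couplings of F with a Rademacher vector x. This is the Rademacher version of Fernique's functional.

**Lemma 3.**

(a) |𝓡(F) − 𝓡(F′)| ≤ 𝔼‖F−F′‖_1.

(b) If F′ is centred and independent of F, then 𝓡(F) ≤ 𝓡(F+F′).

(c) If φ : ℝ → ℝ is L-Lipschitz and is applied to each coordinate, then 𝓡(φ(F)) ≤ L𝓡(F).

*Proof.* Part (a) is immediate. For (b), take (x,F) independent of F′.

Part (c) is a form of the contraction principle. Assume L = 1 and change one coordinate at a time. Condition on (x_j)_{j≠i} and let c be a conditional median of F_i. Replace x_i by x_i′ = sign(F_i−c), breaking ties at random so that x_i′ is conditionally uniform. The new sign vector is Rademacher, and the other terms are unchanged. Conditionally,
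$$\mathbb E\,x_i'F_i=\mathbb E|F_i-c|\ge \mathbb E\,x_i(\varphi(F_i)-\varphi(c))=\mathbb E\,x_i\varphi(F_i).\qquad∎$$

Let θ(t) be the symmetric q-stable Lévy process whose Lévy measure ν satisfies ν{|u|>w} = w^{-q}. It has finite moments of every order below q. For a finitely supported positive measure π on ℝ^J, take independent copies θ_f and set
$$F_\pi(t)=\sum_f\theta_f(t\pi(f))\,f,\qquad F_\pi=F_\pi(1).$$
We use the following standard properties.

- F_π(t) has the law of t^{1/q}F_π.
- F_{π+π′} has the law of the sum of independent copies of F_π and F_{π′}.
- The process ⟨a,F_π(t)⟩ has the law of θ(t∫|⟨a,f⟩|^q dπ).
- The jumps of F_π(t) form a Poisson process. Its intensity is the image of π⊗ν under (f,u) ↦ uf.

The next lemma is the key step. It says that if a measure can be chosen to correlate with a given sign vector, then the stable vector of the *averaged* measure correlates with a Rademacher vector.

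**Lemma 4.** For each ε > 0 there is C(q,ε) with the following property. Let J be finite. For each x ∈ {±1}^J, let π_x be a finitely supported positive measure on ℝ^J. With x Rademacher, put
$$d_i(x)=\int|f_i|^q\,d\pi_x,\qquad \pi=\mathbb E\pi_x,\qquad B=\sum_{i\in J}\big(1+\mathbb E d_i(x)^2\big).$$
Then
$$\mathbb E\langle x,d(x)\rangle\le C(q,\varepsilon)\,\mathcal R(F_\pi)+\varepsilon B.$$

*Proof.* Write d̄_i = 𝔼d_i(x). Each of |J|, Σ√d̄_i, Σd̄_i and Σd̄_i² is at most B. Fix 0 < t < 1. Let U_i be the indicator that coordinate i of F_π(·) has a jump of modulus greater than 1 during [0,t]. We identify 0/1 vectors with subsets of J.

*Step 1: we show that*
$$\mathcal R(U)\ge t\big(\mathbb E\langle x,d(x)\rangle-3t^{1/8}B\big).\tag{2}$$

Let τ_x be the image of π_x⊗ν under (f,u) ↦ {i : |uf_i| > 1}, restricted to nonempty sets. This is a finite measure, and τ_x{e : i ∈ e} = d_i(x). Put τ = 𝔼τ_x. Then U is the union of a Poisson collection of sets with intensity tτ.

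Take h = t/L with L large. Consider L independent random sets, each equal to a nonempty e with probability hτ(e) and empty otherwise. Let U^l be the union of the first l of them. As L → ∞, U^L converges to U in law, so 𝓡(U^L) → 𝓡(U).

We couple U^l with a Rademacher vector x inductively, starting from U^0 = ∅. Suppose (x,U^l) has been constructed. We have ℙ(U_i^l=1) ≤ t d̄_i, and a Bernoulli variable of mean w has entropy at most 2√w. Therefore
$$I(x;U^l)\le H(U^l)\le2\sqrt t\,B.$$

Marton's inequality [Ma] says that a law on {±1}^J with relative entropy D from the uniform law can be coupled with the uniform law at expected Hamming distance at most √(|J|D/2). Apply it to the conditional law of x given U^l. We obtain a Rademacher vector x′ that is *independent of U^l* and satisfies
$$\mathbb E\,\#\{i:x_i\ne x_i'\}\le\sqrt{|J|\,I(x;U^l)/2}\le t^{1/4}B.$$

Given (x,x′,U^l), choose a nonempty set e with probability hτ_{x′}(e), and the empty set otherwise. Put U^{l+1} = U^l ∪ e. Since x′ is independent of U^l, the set U^{l+1} has the required law.

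Now use the inequality x_i(1−U_i^l) ≥ x_i′ − 2·1_{x_i≠x_i′} − U_i^l, Cauchy–Schwarz, and the same independence:
$$\begin{aligned}\mathbb E\langle x,U^{l+1}-U^l\rangle&=h\,\mathbb E\sum_i x_i(1-U_i^l)\,d_i(x')\\&\ge h\big(\mathbb E\langle x',d(x')\rangle-2t^{1/8}B-tB\big).\end{aligned}$$
Summing over l and letting L → ∞ proves (2).

*Step 2: U is close to a Lipschitz image of F_π(t).* For δ > 0 put φ(u) = min{1,(|u|−1)_+/δ}, and let
$$\alpha(w)=\mathbb E\big|\varphi(\theta(w))-\mathbf 1\{\theta\text{ has a jump of modulus}>1\text{ in }[0,w]\}\big|.$$
Split θ into its jumps of modulus greater than 1, which arrive at rate 1, and an independent remainder θ′. As w → 0, the contributions to α(w) are as follows.

- No large jump contributes at most 𝔼φ(θ′(w)) = o(w). Indeed, w^{-1}𝔼φ(θ′(w)) tends to the integral of φ against the Lévy measure of θ′ [Sa, Corollary 8.9], and this integral is zero.
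- Exactly one large jump contributes at most wν{1<|u|<1+δ} + o(w) ≤ qδw + o(w).
- Two or more large jumps contribute O(w²).

Since q < 2 and α ≤ 1, it follows that α(w) ≤ 2δw + C_δw² for all w ≥ 0. Apply this to coordinate i with w = t d̄_i. Lemma 3(a) and (c) give
$$\mathcal R(U)\le\delta^{-1}t^{1/q}\mathcal R(F_\pi)+(2\delta t+C_\delta t^2)B.$$
Combine this with (2) and divide by t. Finally choose δ, and then t, so that 2δ + C_δt + 3t^{1/8} ≤ ε. ∎

Call λ ∈ (0,1]^m a *dyadic weight* if each λ_i is a power of 2 and Σλ_i ≤ 1. Its *levels* are the sets J_k = {i : λ_i = 2^{-k}}. A superscript k denotes the restriction of a vector to J_k. The next estimate does not depend on the number of levels.

**Lemma 5.** Let λ be a dyadic weight, and let a_i = (a_{ij})_j ∈ ℝ^n for i ≤ m. Let π be a finitely supported measure of mass at most 1 on the unit sphere of ℓ_q^n. Put Y = F_π and F_i = ⟨a_i,Y⟩, and define
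$$\Sigma_1=\Big(\sum_j\Big(\sum_i\lambda_i^{2/p}a_{ij}^2\Big)^{p/2}\Big)^{1/p},\qquad \Sigma_2=\Big(\int\sum_i|\langle a_i,g\rangle|^q\,d\pi(g)\Big)^{1/q}.$$
Then, for every integer L ≥ 1,
$$\sum_k2^{-k/p}\,\mathcal R(F^k)\le C_pL\big(\Sigma_1+2^{-L/(2p)}\Sigma_2\big).$$

*Proof.* For each k take any coupling of F^k with a Rademacher vector x^k. Realize all these couplings on one probability space together with Y. Different x^k may be dependent. Put
$$b^k=\mathbb E[x^k\mid x^{k-L},x^{k-2L},\dots],\qquad D^k=x^k-b^k.$$
We must bound 𝔼Σ_iλ_i^{1/p}(D_i+b_i)F_i. Let w = 2p. Its conjugate exponent w′ is less than q, so
$$\sum_j\|Y_j\|_{L_{w'}}^q\le C_p,\qquad \sum_i\|F_i\|_{L_{w'}}^q\le C_p\Sigma_2^q.\tag{3}$$

Along each residue class of k modulo L, the D^k are martingale differences. Apply Khintchine's inequality within each level and (1) within each residue class. This gives, for every j,
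$$\Big\|\sum_i\lambda_i^{1/p}a_{ij}D_i\Big\|_{L_w}\le C_pL\Big(\sum_i\lambda_i^{2/p}a_{ij}^2\Big)^{1/2}.$$
Multiply the sum on the left by Y_j, take expectations and sum over j. Hölder's inequality and (3) give 𝔼Σ_iλ_i^{1/p}D_iF_i ≤ C_pLΣ_1.

For the other term, Pinsker's inequality and the independence of the coordinates of x^k give
$$\sum_{i\in J_k}\mathbb Eb_i^2\le2I(x^k;x^{k-L},x^{k-2L},\dots)\le2\sum_{l\le k-L}|J_l|.$$
Multiplying by 2^{-k} and summing gives Σλ_i𝔼b_i² ≤ 4·2^{-L}. Since |b_i| ≤ 1,
$$\sum_i\lambda_i\|b_i\|_{L_w}^p\le\sum_i\lambda_i(\mathbb Eb_i^2)^{1/2}\le2\cdot2^{-L/2}.$$
Hölder's inequality and (3) now give 𝔼Σ_iλ_i^{1/p}b_iF_i ≤ C_p2^{-L/(2p)}Σ_2. ∎

## 4. Proof of Proposition 2

By scaling, take a = 1. Then v(g) ≥ 0 and ‖v(g)‖_1 ≤ 1 for every unit vector g of ℓ_q^n. We first show that a random sign vector can be corrected cheaply, with each level corrected separately.

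**Lemma 6.** For each η > 0 there is σ_0(p,η) > 0 such that the following holds when σ(S) ≤ σ_0. For every dyadic weight λ there is a map z : {±1}^m → [0,∞)^m such that z^k(x) depends only on x^k, and
$$\langle x-z(x),v(g)\rangle\le\eta\quad\text{for all $x$ and all unit $g$},\qquad \sum_i\lambda_i\,\mathbb Ez_i(x)\le\eta.$$

*Proof.* The last inequality confines z to a compact set. It therefore suffices to treat a finite set 𝒩 of unit vectors g.

Consider the linear program in nonnegative variables t, ψ_k(g) and z^k(x^k) that minimizes t + Σλ_i𝔼z_i subject to
$$\langle x^k-z^k(x^k),v^k(g)\rangle\le\psi_k(g),\qquad \sum_k\psi_k(g)\le t.$$
It is feasible and bounded below. We must show that its value is at most η.

By duality, the value equals Σ_kV_k, where
$$V_k=\mathbb E\int\langle x^k,v^k(g)\rangle\,d\pi_{k,x^k}(g)$$
for some positive measures π and π_{k,x^k} on 𝒩 satisfying
$$\pi(\mathcal N)\le1,\qquad \mathbb E\pi_{k,x^k}\le\pi,\qquad \int v_i\,d\pi_{k,x^k}\le2^{-k}\quad(i\in J_k,\ \text{all }x^k).\tag{4}$$
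These three constraints correspond to the variables t, ψ and z respectively.

Let G_i be independent standard Gaussian vectors in ℝ^d, and put a_i = S_i^*G_i. For fixed G, apply Lemma 4 to the images of the measures 2^kπ_{k,x^k} under g ↦ (⟨a_i,g⟩)_{i∈J_k}. Here
$$d_i(x^k)=2^k\int|\langle G_i,S_ig\rangle|^q\,d\pi_{k,x^k}(g).$$
Let κ ∈ (0,1] be the q-th absolute moment of a standard Gaussian. Then 𝔼_G d_i = κ2^k∫v_i dπ_{k,x^k}. Minkowski's inequality and (4) give 𝔼_G d_i² ≤ 3.

Let F be as in Lemma 5. By (4) and Lemma 3(b), the stable vector of the averaged measure has 𝓡 at most 2^{k/q}𝓡(F^k). Averaging Lemma 4 over G and multiplying by 2^{-k} gives
$$\kappa V_k\le C(q,\varepsilon)\,2^{-k/p}\,\mathbb E_G\mathcal R(F^k)+4\varepsilon\,2^{-k}|J_k|.$$

Each a_{ij} is Gaussian with variance |S_ie_j|². Minkowski's inequality in L_s, together with ‖(λ_i^{2/p})_i‖_s ≤ 1, gives 𝔼_GΣ_1 ≤ C_pσ(S). Also 𝔼_GΣ_2 ≤ 1. Lemma 5 now yields
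$$\kappa\sum_kV_k\le C(q,\varepsilon)\,C_pL\big(\sigma_0+2^{-L/(2p)}\big)+4\varepsilon.$$
Choose ε, then L, then σ_0, so that the right side is at most κη. ∎

*Proof of Proposition 2.* Put N = ⌈6/δ⌉ and
$$K=\{y\in\mathbb R^m:\langle y,v(g)\rangle\le2\text{ for all unit }g\}.$$
For a finitely supported random vector W in K∩ℤ^m, define
$$c_i(W)=N^2\Delta(W,e_i)+(-\mathbb EW_i)_+.$$

It suffices to find W with c_i(W) < 1 for all i. For such a W, take u_i = Ne_i. Then Δ(W,6u_i) ≤ 6/N ≤ δ. Moreover 𝔼W_i ≥ −1, so 𝔼W+Nx ∈ K implies ⟨x,v(g)⟩ ≤ 3/N ≤ δ for all unit g.

Each c_i is convex in the law of W. By convex separation, as in [GFL], it is enough to find, for each probability vector ω, some W with Σω_ic_i(W) < 1.

Let λ_i be the largest power of 2 not exceeding (ω_i+1/m)/2. Then λ is a dyadic weight and ω ≤ 4λ. Let M ≥ 2 be an integer, to be chosen in terms of N only. Take z from Lemma 6 with η = M^{-3}.

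Let X be uniform on {−M,…,M}^m. Given X, let x have independent sign coordinates with means X_i/M. Unconditionally, x is Rademacher. Let ξ be uniform on {0,1}^m and independent of X. Rounding each coordinate down, put
$$Z=\big\lfloor M\,\mathbb E[z(x)\mid X]\big\rfloor,\qquad W=X-Z-\xi.$$
For unit g we have ⟨W,v(g)⟩ ≤ Mη+1 ≤ 2, so W ∈ K. Also
$$-\mathbb EW_i=\tfrac12+\mathbb EZ_i,\qquad \sum_i\lambda_i\mathbb EZ_i\le M^{-2}.$$

The pairs (W^k,ξ^k) for different k are independent. Hence
$$\sum_{i\in J_k}I(\xi_i;W)\le I(\xi^k;W^k)=H(W^k)-H(X^k-Z^k).$$
The two entropies satisfy
$$H(W^k)\le|J_k|\log(2M+2)+H(Z^k),\qquad H(X^k-Z^k)\ge|J_k|\log(2M+1)-H(Z^k).$$
Comparison with the geometric law of ratio 1/M gives H(Z_i) ≤ (log M)𝔼Z_i + 2/M. Multiplying by 2^{-k} and summing over the levels, we get
$$\sum_i\lambda_iI(\xi_i;W)\le\frac1{2M}+\frac{2\log M}{M^2}+\frac4M\le\frac6M.$$

The conditional laws of W given ξ_i = 0 and ξ_i = 1 are translates of each other by e_i. Their total variation distance is at least Δ(W,e_i), by convexity. It is at most √(2I(ξ_i;W)), by Pinsker's inequality. Therefore Σλ_iΔ(W,e_i) ≤ √(12/M), and
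$$\sum_i\omega_ic_i(W)\le\tfrac12+4\big(N^2\sqrt{12/M}+M^{-2}\big).$$
This is less than 1 for large M. ∎

## 5. Halving a weighted graph

To obtain the optimal rate, the same signs must also halve σ². This section gives the certificate for that.

Let J be a finite set with vertex weights μ_i > 0. Symmetric edge weights w_{ij} ≥ 0 have *load at most Λ* if Σ_jw_{ij} ≤ Λμ_i for every i.

**Lemma 7.** Suppose that w has load at most Λ and that w_{ij} ≤ ηΛ min(μ_i,μ_j), where 0 < 12η ≤ δ. Put ω = 2exp(−δ²/(28800η)). The following property of x ∈ {±1}^J has a certificate with loss 1/10: there is a set 𝓑 of ordered pairs such that
$$\sum_{i:\,(i,j)\in\mathcal B}w_{ij}\le\frac{120\,\omega}{\delta}\Lambda\mu_j\quad\text{for all }j,\qquad \sum_{j:\,x_j=x_i,\ (i,j)\notin\mathcal B}w_{ij}\le(\tfrac12+\delta)\Lambda\mu_i\quad\text{for all }i.\tag{5}$$

*Proof.* Order J so that μ is nondecreasing. Put b_{ij} = w_{ij}/(Λμ_i), so that b_{ij} ≤ η and Σ_jb_{ij} ≤ 1. Define
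$$L_{ij}(y)=\sum_{k\le j}b_{ik}y_k,\qquad h_j(y)=\sum_ib_{ji}\big(|L_{ij}(y)|-\delta\big)_+.$$
The functions h_j are convex.

Let Y be uniform on [−60,60]^J. Hoeffding's inequality gives ℙ(|L_{ij}(Y)| > δ/2) ≤ ω. Hence 𝔼h_j(Y) ≤ 60ω.

If |L_{ij}(Y)| ≤ δ/2, then the i-th term of h_j vanishes at both Y and Y+6e_k. Therefore
$$\mathbb E\|h(Y+6e_k)-h(Y)\|_1\le6\omega\sum_{j\ge k}\sum_ib_{ji}b_{ik}=6\omega\sum_{j\ge k}\frac{\mu_k}{\mu_j}\sum_ib_{ki}b_{ij}\le6\omega.\tag{6}$$

Let ζ be uniform on [0,120ω]^J and independent of Y. Take
$$X=(Y,h(Y)+\zeta),\qquad K=\{(y,t):t_j\ge h_j(y)\text{ for all }j\},\qquad u_k=(e_k,0).$$
Consider the random vector (Y+6e_k, h(Y+6e_k)+ζ). Its total variation distance from X is at most 6/120. By (6), its distance from X+6u_k is also at most 6/120. So the loss is at most 1/10.

If 𝔼X+Σx_ku_k ∈ K, then h_j(x) ≤ 120ω for all j. Let 𝓑 = {(i,j) : |L_{ij}(x)| > 2δ}. The first inequality in (5) follows at once.

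For the second, fix i and let j be the last index with (i,j) ∉ 𝓑. If there is no such index, there is nothing to prove. Otherwise
$$\sum_{k\le j,\ x_k=x_i}b_{ik}\le\tfrac12\big(1+|L_{ij}(x)|\big)\le\tfrac12+\delta.\qquad∎$$

## 6. The upper bound in Theorem A

### Halving a matrix

For a square matrix A, let σ(A)² be the norm of (|A_{ij}|²) on ℓ_s. Let ρ(A) be the largest ℓ_q norm of a row of A. Neither quantity increases when entries are erased, that is, replaced by zero.

Clearly ρ(A) ≤ ‖A‖. Also σ(A) ≤ ‖A‖, because for Rademacher x,
$$\sum_i\Big(\sum_j|A_{ij}f_j|^2\Big)^{p/2}\le\mathbb E\sum_i\Big|\sum_jA_{ij}x_jf_j\Big|^p\le\|A\|^p\|f\|_p^p.$$

Put γ = (1/q−1/2)/4 and β = 1/2+3γ, so that β < 1/q. Fix 0 < δ_0 ≤ 1/20 with ((1+δ_0)/2)^{1/q} ≤ 2^{-β}. Let σ_0 = σ_0(p,δ_0) be given by Proposition 2.

**Lemma 8.** Suppose that ‖A‖ ≤ a, ρ(A) ≤ b and σ(A) ≤ σ_0 min(a,b). The following property has a certificate with loss 1/5: both sets J_± = {j : x_j = ±1} satisfy
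$$\|A_{J_\pm}\|\le2^{-\beta}a,\qquad \rho(A_{J_\pm})\le2^{-\beta}b.$$

*Proof.* Consider two families indexed by the columns of A:
$$S_jg=\sum_iA_{ij}g_i,\qquad S_j'g=(A_{ij}g_i)_i.$$
The first is bounded by a, by duality. The second has unrestricted rank. It is bounded by b, because |S_j′g|^q ≤ Σ_i|A_{ij}g_i|^q. Both families have σ equal to σ(A).

Apply Proposition 2 to each family, for both x and −x. The total loss is 4δ_0 ≤ 1/5. For the first family we get Σ_{j∈J_±}|S_jg|^q ≤ ½(1+δ_0)a^q‖g‖_q^q, which gives the norm bound. The corresponding inequality for the second family, at g = e_i, gives the row bound. ∎

### A change of density

We use a change of density in the manner of Weis [We]. Let T ≠ 0 have zero diagonal, and put Q_{ij} = |T_{ij}|²/‖T‖². Then Q is a contraction on ℓ_s. With powers taken coordinatewise, the map
$$\mu\mapsto\tfrac13\big((Q\mu^{1/s})^s+(Q^{t}\mu^{1/s'})^{s'}+n^{-1}\mathbf 1\big)$$
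sends {μ ≥ 0 : Σμ_i ≤ 1} continuously into itself. By Brouwer's theorem it has a fixed point μ. This μ is strictly positive, and it satisfies Qμ^{1/s} ≤ 3μ^{1/s} and Q^tμ^{1/s′} ≤ 3μ^{1/s′}.

Fix μ for the rest of the proof and put
$$c_{ij}=\mu_i^{1/s'}|T_{ij}|^2\mu_j^{1/s},\qquad w_{ij}=c_{ij}+c_{ji}.$$
Then w has load at most 6‖T‖².

Let A be obtained by keeping the entries of T in some set of positions. Suppose that, over these positions, c has row sums at most αμ_i and column sums at most α′μ_j. Hölder's inequality gives the Schur test
$$\sigma(A)^2\le\alpha^{1/s'}(\alpha')^{1/s}.\tag{7}$$

### The recursion

Call an index set J *N-good* if its unordered pairs can be divided into *active* and *discarded* pairs so that:

- ‖T_J‖ ≤ 2^{(1/2+2γ)N};
- w, restricted to the active pairs, has load at most (1+1/N)2^N;
- the entries of T on the discarded pairs form a matrix with σ² ≤ 1/N.

**Lemma 9.** There is N_0 = N_0(p) ≥ 2 such that, for N ≥ N_0 and N′ = ⌈N/2⌉, every N-good set splits into at most 2^{N−N′} sets that are N′-good.

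*Proof.* Throughout, N is large in terms of p only. Set
$$\delta=N^{-3},\qquad \eta=N^{-8},\qquad k=\lceil13\log_2N\rceil,\qquad t=N-N'-k,$$
so that N/3 ≤ t ≤ N/2. For 0 ≤ l ≤ t put
$$\Lambda_l=(1+1/N)\,2^N(\tfrac12+\delta)^l,\qquad \rho_l=2^{(1/2+2\gamma)N-\beta l}.$$

We halve t times and then split each resulting set into 2^k parts. During the halvings, some active pairs are moved to a third class of *marked* pairs. The final splitting will separate every marked pair.

For a current set J, let A be T_J with the marked entries erased. After l halvings we maintain the following conditions.

1. The active pairs have load at most Λ_l.
2. The discarded entries have σ² ≤ 1/N + l2^{-N}.
3. For each i, the sum of min(μ_i,μ_j) over marked pairs {i,j} is at most lμ_i/η.
4. ρ(A) ≤ ρ_l and ‖A‖ ≤ (1+2lN⁴)ρ_l.

They hold for l = 0. Assume that they hold for some l < t. By (7),
$$\sigma(A)^2\le\Lambda_l+1\le3\cdot2^{N-l}.$$
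Since l ≤ N/2, we have ρ_l ≥ 2^{γN/2}·2^{(N−l)/2}. Hence
$$\sigma(A)\le\sigma_0\rho_l.\tag{8}$$

*Marking.* Mark every active pair with w_{ij} > ηΛ_l min(μ_i,μ_j). By condition 1, this adds at most μ_i/η to the sum in condition 3. In particular, each i has at most 1/η newly marked partners j with μ_j ≥ μ_i.

The newly erased entries therefore form a sum E′+E″. Here E′ has at most 1/η nonzero entries in each row, and E″ has at most 1/η in each column. Cauchy–Schwarz and Hölder give
$$|(E'f)_i|^2\le\eta^{-1}\sum_j|A_{ij}f_j|^2,\qquad |(E''f)_i|^p\le\rho(A)^p\sum_{j:\,E''_{ij}\ne0}|f_j|^p.$$
Thus ‖E′‖ ≤ η^{-1/2}σ(A) and ‖E″‖ ≤ η^{-1/p}ρ(A). Each is at most N⁴ρ_l. The updated A has norm at most (1+2(l+1)N⁴)ρ_l. It still satisfies ρ(A) ≤ ρ_l and (8).

*Halving.* Apply Lemma 8 to the updated A, and Lemma 7 to the remaining active pairs. The total loss is 1/5+1/10 < 1/3, so one sign vector has both properties. Split J according to this sign vector. Conditions 3 and 4 then hold for l+1.

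Discard each active pair {i,j} for which (i,j) or (j,i) lies in 𝓑. The second inequality in (5) gives condition 1. Now apply (7) separately to the active positions in 𝓑 and to their transposes, using the first inequality in (5). It shows that σ² of the discarded entries increases by at most
$$2\Lambda_l\,(120\,\omega/\delta)^{\min(1/s,\,1/s')}.$$
Here ω = 2exp(−N²/28800), so the increase is at most 2^{-N}. This gives condition 2.

*Final splitting.* Take one of the at most 2^t resulting sets. Define
$$w'_{ij}=\begin{cases}w_{ij}&\text{on active pairs},\\ N^{-12}\Lambda_t\min(\mu_i,\mu_j)&\text{on marked pairs},\\0&\text{otherwise}.\end{cases}$$
By conditions 1 and 3, w′ has load at most (1+δ)Λ_t.

Choose a colouring with 2^k colours that minimizes the total w′-weight of monochromatic pairs. Recolouring a single vertex cannot decrease this total. So w′ has load at most (1+δ)Λ_t2^{-k} on each colour class.

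This load is less than N^{-12}Λ_t. A monochromatic marked pair would violate that bound at its endpoint of smaller μ-weight. Hence T_J = A_J for every colour class J.

It remains to check that each class is N′-good. Since t ≥ N/3 and k = O(log N),
$$\|T_J\|\le(1+N^5)\,2^{(1/2+2\gamma)(N'+k)-\gamma t}\le2^{(1/2+2\gamma)N'}.$$
Since (1+2δ)^{t+1} = 1+O(N^{-2}), the active load is at most
$$(1+1/N)(1+2\delta)^{t+1}2^{N'}\le(1+1/N')\,2^{N'}.$$
Finally, the discarded entries have σ² ≤ 1/N + t2^{-N} ≤ 1/N′. ∎

### Conclusion

The case r = 1 is trivial. For r ≥ 2 put N = ⌊log₂r⌋, and scale T so that ‖T‖² = 2^N/6. The whole index set is then N-good, with all pairs active.

Apply Lemma 9 repeatedly until the parameter is below N_0. This produces at most 2^N ≤ r sets. Each of them satisfies
$$\|T_J\|\le2^{N_0}\le\sqrt{12}\;2^{N_0}\,r^{-1/2}\|T\|.$$
This proves the upper bound for p > 2. Transposition gives it for 1 < p < 2. ∎

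## 7. Optimality

By transposition, assume p ≥ 2. Let ε_1,…,ε_{2r} be independent uniform signs. Consider tuples f = (f_1,…,f_{2r}), where f_k is a function of ε_1,…,ε_{k−1}, with norm (Σ_k‖f_k‖_{L_p}^p)^{1/p}. After a diagonal rescaling, this space is ℓ_p on the indices (k,ε_1,…,ε_{k−1}). Define
$$(Tf)_l=\sum_{k<l}\varepsilon_kf_k.$$
This operator has zero diagonal. By (1) and Hölder's inequality, ‖T‖ ≤ C_p√r.

A partition of the indices into r parts is given by colours χ_k ∈ {1,…,r}, where χ_k is a function of ε_1,…,ε_{k−1}. The corresponding block-diagonal part D of T is
$$(Df)_l=\sum_{k<l}\mathbf 1\{\chi_k=\chi_l\}\,\varepsilon_kf_k,$$
and ‖D‖ = max_J‖T_J‖.

Take each f_k to be a constant function, equal to an independent random sign ξ_k. Then ‖f‖^p = 2r. For every value of ε, at least r indices l repeat an earlier colour. Each such l has 𝔼_ξ|(Df)_l|^p ≥ 1. Thus 𝔼_ξ‖Df‖^p ≥ r, and
$$\max_J\|T_J\|\ge2^{-1/p}\ge c_p\,r^{-1/2}\|T\|.$$
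This completes the proof of Theorem A. ∎

## 8. Proof of Corollary B

Theorem A extends to zero-diagonal operators on ℓ_p(ℕ), by compactness of {1,…,r}^ℕ.

Let χ be a character of ℓ_∞. The functional T ↦ χ(diag T) is a norm-one extension of χ. Let φ be any norm-one extension.

Let P be a coordinate projection with χ(P) = 1, and let q be conjugate to p. For every operator T and scalar z,
$$\|P+z(1-P)T\|\le(1+|z|^p\|T\|^p)^{1/p},\qquad \|P+zT(1-P)\|\le(1+|z|^q\|T\|^q)^{1/q}.$$
Both bounds are 1+o(|z|) as z → 0. Applying φ shows that φ((1−P)T) = φ(T(1−P)) = 0 for all T. Hence φ(T) = φ(PTP).

Now let T have zero diagonal, and pave it with r parts. Exactly one of the corresponding projections P has χ(P) = 1. Therefore |φ(T)| ≤ C_pr^{-1/2}‖T‖ for every r, so φ(T) = 0. Thus φ(T) = χ(diag T) for all T. ∎

**Remark.** We have not estimated C_p. The argument uses the jumps of a q-stable process, so it does not show that C_p stays bounded as p → 2.
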